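\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\zo}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathop{\mathbb{E}}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Linear list-approximation for short programs\\ with almost logarithmic overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Call a program for an $n$-bit string $x$ \emph{$c$-short} if its length exceeds the Kolmogorov complexity of $x$ by at most $c$. Bauwens and Zimand showed that in probabilistic polynomial time one can list $n$ strings, one of which is an $O(\log^2 n)$-short program for $x$. They also showed that with lists of this size the overhead $c$ is at least logarithmic, whatever the running time. We reduce the overhead in polynomial time, and the number of random bits, to $O(\log n\log\log n)$. The list has $O(n/(\log n\log\log n))$ elements, which is optimal for this overhead. The construction also gives explicit extractors that have optimal entropy loss and seed length $O(\log n\log\log n)$, for every min-entropy and constant error.
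\end{abstract}

\section{Introduction}

A shortest program for a string $x$ cannot be computed from $x$, and neither can its length, the Kolmogorov complexity $C(x)$. The situation changes if we accept a list of candidates. Bauwens, Makhlin, Vereshchagin and Zimand~\cite{bmvz} computed, for $x$ of length $n$, a list of $O(n^2)$ strings containing a program for $x$ of length $C(x)+O(1)$, and proved that deterministic algorithms need quadratic size. Teutsch~\cite{teutsch} obtained such a list, of polynomial size, in polynomial time.

Bauwens and Zimand~\cite{bz14} found that randomness brings the size down to $n$. With probability $1-\delta$, their list contains a program of length $C(x)+O(\log(n/\delta))$. This algorithm needs exponential space. In their polynomial-time algorithm the \emph{overhead}, that is, the excess over $C(x)$, is $O(\log^2(n/\delta))$. Later they gave a polynomial-time compressor to a target length $m$ with overhead $O(\log m\cdot\log(n/\delta))$~\cite{bz23}, which for constant $\delta$ is still $O(\log^2 n)$ in the worst case.

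The square comes from the seed length of explicit extractors that extract all the entropy of the source. Guruswami, Umans and Vadhan~\cite{guv} achieve seed length $O(\log^2 n)$. The extractors of Dvir, Kopparty, Saraf and Sudan~\cite{dkss} and of Ta-Shma and Umans~\cite{tu} have logarithmic seed and leave a $1/\mathrm{polylog}\,n$ fraction of the entropy behind. Repeating them gives seed length $O(\log^2 n/\log\log n)$ for constant error. We know of no better earlier bound that holds for all min-entropies; see~\cite{cw} for a recent account of explicit extractors.

In this paper we obtain, in polynomial time and for $\delta\ge 1/n$, overhead
\[
O\big(\log n\cdot(\log\log n+\log(1/\delta))\big).
\]
The same expression bounds the number of random bits. It also bounds the overhead of compression to a target length, and the seed length of an explicit extractor with error $\delta$ and optimal entropy loss. The bound is never worse than the worst-case bound $O(\log n\cdot\log(n/\delta))$ of~\cite{guv,bz23}, and it is asymptotically smaller when $\delta=n^{-o(1)}$. For constant $\delta$ it is within a factor $O(\log\log n)$ of the lower bound. We do not remove this last factor. The results are stated in Section~\ref{s:ub}, the construction is in Section~\ref{s:con}, and Section~\ref{s:lb} compares them with the lower bounds.

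\medskip
\textbf{Discussion: where the saving comes from.}
The usual way to extract all the entropy is to extract half of what is left, $\log n$ times~\cite{wz}. Each round pays $\log n$ random bits, because it must find the remaining entropy in a long string. We avoid repeating this search. We keep a buffer, which is an invertible linear image of $x$, and arrange that the information not yet extracted is concentrated near its beginning, with geometrically decreasing amounts in segments of geometrically increasing length. A round reads only a short prefix. It then restores the arrangement by moving information from every segment to the preceding one. All segments can use the same seed, and $O(\log\log n)$ bits suffice.

Maintaining this buffer is the main new idea. It is inspired by the way misplaced elements are controlled in the sorting network of Ajtai, Koml\'os and Szemer\'edi~\cite{aks}. Keeping unextracted entropy in a buffer is familiar from the zig-zag product~\cite{crvw}. We accumulate the output by steps in expander graphs, as in~\cite{gw}; walks with weakly random steps are studied in~\cite{dmoz}.

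The buffer requires a linear condenser that has a very short seed and works at every entropy, however small compared with the length. Following Raz~\cite{raz}, we build it from a somewhere condenser and a merger. Our somewhere condenser has the form used by Li and Zhong~\cite{lz}, who rely on dimension expanders and, for general sources, on the polynomial Freiman--Ruzsa theorem. We use shifts, as in the dimension expanders of Dvir and Shpilka~\cite{ds}, and give a direct entropy proof. It combines Tao's entropic Balog--Szemer\'edi--Gowers argument~\cite{tao} with an inequality of the kind used for polar codes~\cite{arikan}. The merger is that of Dvir and Wigderson~\cite{dw}. Its analysis is that of~\cite{dkss}, preceded by a random projection as in Green and Ruzsa~\cite{gr}.

\section{Preliminaries}

The universal machine $U$ is standard in the sense of~\cite{bz14}: programs for any other machine can be translated into programs for $U$ in polynomial time, with $O(1)$ increase in length. A \emph{$c$-short program} for $x$ is a program for $x$ of length at most $C(x)+c$. We write $C(x\mid z)$ for plain conditional complexity and $H$ for Shannon entropy. Logarithms are binary, and are rounded up where an integer is needed. Strings of length $m$ are identified with vectors in $\F_2^m$.

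Throughout, $n$ is the length of the input. We assume that $n$ is large, since bounded $n$ can be absorbed in the constants. Every string whose complexity is measured has length $\poly(n)$, while conditions are arbitrary. We write $A\lesssim B$ for $A\le B+O(\log n)$, where the hidden constant does not depend on the strings or the conditions. By \emph{parameters} we mean a bounded number of integers of $O(\log n)$ bits, such as lengths and indices. We use two standard facts~\cite{lv}.
\begin{itemize}
\item[(F1)] If $a$ lies in a set of size at most $2^h$ that can be enumerated from $z$ and parameters, then $C(a\mid z)\lesssim h$.
\item[(F2)] $C(a,b\mid z)=C(a\mid z)+C(b\mid a,z)\pm O(\log n)$. In particular, if $b$ is computable from $a$, $z$ and parameters, then $C(a\mid b,z)=C(a\mid z)-C(b\mid z)\pm O(\log n)$.
\end{itemize}

A function $\Ext:\zo^n\times\zo^d\to\zo^m$ is a \emph{$(k,\eps)$ extractor} if, for every $X$ of min-entropy at least $k$ and an independent uniform $Y$, the distribution of $\Ext(X,Y)$ is $\eps$-close to uniform. For integer $k$ it suffices to check $X$ uniform on a set of size $2^k$. The \emph{entropy loss} is $k+d-m$, and \emph{explicit} means computable in polynomial time.

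\begin{theorem}[\cite{guv}]\label{t:guv}
For all $k\le n$ and $\eps>0$ there are explicit $(k,\eps)$ extractors on $n$-bit strings with
\begin{itemize}
\item[(a)] $d=O(\log(n/\eps))$ and $m\ge k/2$;
\item[(b)] $d=\log n+O(\log k\cdot\log(k/\eps))$ and entropy loss $2\log(1/\eps)+O(1)$.
\end{itemize}
\end{theorem}

Fields of characteristic two can be constructed deterministically in time polynomial in their degree~\cite{shoup}. For even $m$ and $k\ge1$, let $G_m:\F_2^m\to\F_2^k$ be the small-bias generator of~\cite{aghp}. It maps $(\alpha,\beta)\in\F_{2^{m/2}}^2$ to the bits $\langle\alpha^j,\beta\rangle$, $0\le j<k$. For uniform $w$, every nontrivial parity of $G_m(w)$ has bias at most $\lambda=k2^{-m/2}$. So convolution with the distribution of $G_m(w)$ multiplies the $\ell_2$ norm of any function of mean zero by at most $\lambda$. It follows that for all $A,B\subseteq\F_2^k$,
\begin{equation}\label{e:mix}
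\#\{(u,w): u\in A,\ u+G_m(w)\in B\}\le 2^m\Big(\frac{|A||B|}{2^k}+\lambda\sqrt{|A||B|}\Big).
\end{equation}

Finally, we need three facts on multiplicities of zeros~\cite{dkss}. A Hasse derivative of order $i$ lowers the multiplicity at a point by at most $i$. The multiplicity of $P\circ\Gamma$ at $y$, for a polynomial map $\Gamma$, is at least that of $P$ at $\Gamma(y)$. The multiplicities of a nonzero polynomial of degree at most $D$ at the points of $\F_q^j$ add up to at most $Dq^{j-1}$.

\section{The upper bounds}\label{s:ub}

For rational $\delta\le1/2$ put
\[
\Delta=\Delta(n,\delta)=\Big\lceil\log n\cdot\log\frac{\log n}{\delta}\Big\rceil .
\]
Our main result is the following.

\begin{theorem}\label{t:main}
There is a probabilistic polynomial-time algorithm that, given $x\in\zo^n$ and $\delta\in[1/n,1/2]$, uses $O(\Delta)$ random bits and lists at most $n/\Delta+1$ strings. With probability at least $1-\delta$, one of them is an $O(\Delta)$-short program for $x$.
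\end{theorem}

It is derived from a result on compression to a target length, in which the decompressor may hold information $z$ that the compressor does not know.

\begin{theorem}\label{t:target}
There are a machine $D$ and a probabilistic polynomial-time algorithm with the following property. Given $x\in\zo^n$, $1\le k\le2n$ and $\delta\in[1/n,1/2]$, the algorithm outputs a string $\xi$ of length $k+O(\Delta)$, and for every $z$ with $C(x\mid z)\le k$ we have $\Pr[D(\xi,z)=x]\ge1-\delta$. The number of random bits is $O(\Delta)$ and does not depend on $k$.
\end{theorem}

\begin{theorem}\label{t:ext}
For all integers $k\le n$ and all $\eps\in[1/n,1/2]$ there is an explicit $(k,\eps)$ extractor on $n$-bit strings with seed length $O(\Delta(n,\eps))$ and entropy loss $2\log(1/\eps)+O(1)$.
\end{theorem}

All three theorems rest on a $k$-bit fingerprint that leaves only polynomially many candidates for $x$. We construct it in Section~\ref{s:con}.

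\begin{theorem}\label{t:key}
There are an integer $c_1$ and a polynomial-time algorithm with the following property. Given $1\le k\le2n$, $\delta\in[n^{-2},1/2]$, $x\in\zo^n$ and a seed $\sigma$, it computes a string $F(x,\sigma)\in\zo^k$. The length of $\sigma$ is $O(\Delta)$ and depends only on $n$ and $\delta$. For all $x$ and $z$ with $C(x\mid z)\le k$,
\[
\Pr_\sigma\big[\,C(x\mid F(x,\sigma),\sigma,z)\le c_1\log n\,\big]\ge1-\delta .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:target}]
Compute $u=F(x,\sigma)$ with error $\delta/2$. The remaining candidates are separated by a random prime, as in~\cite{bfl,bz14}. Let $t$ be the least power of two with $t\ge4n^{c_1+2}$, and choose $\pi$ uniformly among the first $t$ primes. The output $\xi$ consists of a self-delimiting code for $(n,|\sigma|,\pi,x\bmod\pi)$, followed by $\sigma$ and $u$.

The machine $D$ enumerates the $n$-bit strings $x'$ with $C(x'\mid u,\sigma,z)\le c_1\log n$ and prints the first one with the given residue modulo $\pi$. With probability at least $1-\delta/2$, the string $x$ appears in the enumeration. At most $2n^{c_1}$ strings appear, and each $x'\ne x$ is congruent to $x$ modulo at most $n$ primes. So the probability that a wrong string has the right residue is at most $2n^{c_1+1}/t\le\delta/2$.
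\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $z$ be empty. Then $C(x\mid z)\le C(x)+O(1)$, and $C(x\mid z)\le n+c_0$ for some constant $c_0$. Run the algorithm of Theorem~\ref{t:target} with $k=2\Delta,4\Delta,\dots$, stopping at the first value that is at least $n+c_0$. Use the same random bits in all runs, and translate the outputs into programs for $U$. There are at most $n/\Delta+1$ runs. The first with $k\ge C(x\mid z)$ gives, with probability at least $1-\delta$, a program for $x$ of length $C(x)+O(\Delta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ext}]
Put $\eta=\eps/3$. We first construct a $(k,\eta)$ extractor with entropy loss $O(\log n)$. Let $X$ be uniform on a set $S$ of size $2^k$, and let $z$ list $S$. Every $x\in S$ has $C(x\mid z)\le k'=k+c_0$, for an absolute constant $c_0$. Take $F$ with output length $k'$ and error $\eta/2$, and define
\[
\Ext_1(x;\sigma,w)=\big(\sigma,\ F(x,\sigma)+G_m(w)\big).
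\]
For fixed $\sigma$, call $x\in S$ good if $C(x\mid F(x,\sigma),\sigma,z)\le c_1\log n$. Let $\nu(u)$ be the probability that $X$ is good and $F(X,\sigma)=u$. Then $\nu(u)\le2n^{c_1}2^{-k}$, hence $\|\nu\|_2^2\le2n^{c_1}2^{-k}$. After adding $G_m(w)$, the $\ell_1$ distance between $\nu$ and the uniform measure of the same mass is at most
\[
2^{k'/2}\cdot k'2^{-m/2}\cdot\|\nu\|_2\le\eta/2,
\]
for a suitable even $m=\Theta(\log n)$. On average over $\sigma$, the strings that are not good have mass at most $\eta/2$. So $\Ext_1$ is a $(k,\eta)$ extractor, and its loss is $\ell=m-c_0$.

The loss is now reduced by the standard method of~\cite{rrv}. Write $Y=(\sigma,w)$. The outputs of $\Ext_1$ whose probability is less than half the uniform one have total probability at most $\eta$. Conditioned on any other output, $(X,Y)$ has min-entropy at least $\ell-1$. Apply to $(X,Y)$ the $(\ell-1,\eta)$ extractor of Theorem~\ref{t:guv}(b), with a fresh seed, and append the result. The error becomes at most $3\eta$ and the loss $2\log(1/\eps)+O(1)$. Since $\ell=O(\log n)$, the fresh seed has length $O(\Delta(n,\eps))$.
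\end{proof}

\section{Construction of the fingerprints}\label{s:con}

It remains to prove Theorem~\ref{t:key}. There are four steps. We first construct polylogarithmically many linear maps, at least one of which increases the entropy rate of any given set (Lemma~\ref{l:some}). Next we merge them into a seeded map that succeeds with high probability (Proposition~\ref{p:cond}). In the third step we derive the two operations of the algorithm: one moves information to the front of a segment (Lemma~\ref{l:front}), and the other adds information to the fingerprint (Lemma~\ref{l:walk}). In the last step we alternate these operations.

Throughout the section,
\[
s=\big\lceil\log(\log^3 n/\delta)\big\rceil,\qquad p=2^{-s}.
\]
Thus $\log\log n\le s=O(\log n)$ and $s\log n=O(\Delta)$.

\subsection{A linear somewhere condenser}

\begin{lemma}\label{l:bits}
There is a constant $0<\gamma\le1/4$ with the following property. Let $(\alpha,Y)$ and $(\beta,Z)$ be independent pairs of finite random variables, where $\alpha,\beta\in\F_2$. Put $f=H(\alpha\mid Y)$ and $g=H(\beta\mid Z)$. Then
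\[
H(\alpha+\beta\mid Y,Z)\ge\tfrac12(f+g)+\gamma(f+g-2fg).
\]
\end{lemma}

\begin{proof}
The right side is affine in each of $f$ and $g$. By independence, it suffices to prove the inequality for fixed values of $Y$ and $Z$ and then average. After complementing or exchanging the bits, we may assume that $\alpha$ and $\beta$ equal $1$ with probabilities $\theta$ and $\varphi$, where $\varphi\le\theta\le1/2$. Let $h_2$ be the binary entropy function. The ratio
\[
\frac{h_2(2\varphi(1-\varphi))-h_2(\varphi)}{h_2(\varphi)(1-h_2(\varphi))}
\]
is continuous and positive for $0<\varphi<1/2$, and it tends to $1$ at both ends. So it is at least some constant $\gamma'>0$.

The probability that $\alpha+\beta=1$ is at most $1/2$, and it is at least both $\theta$ and $2\varphi(1-\varphi)$. Since $f\ge g$, we get
\[
H(\alpha+\beta)\ge\tfrac34f+\tfrac14\big(g+\gamma'g(1-g)\big)\ge\tfrac12(f+g)+\tfrac14(f-g)+\tfrac{\gamma'}4g(1-f).
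\]
As $f+g-2fg=(f-g)+2g(1-f)$, we can take $\gamma=\min\{1/4,\gamma'/8\}$.
\end{proof}

\begin{lemma}\label{l:shifts}
Fix $\lambda>0$. Given $1\le L<N$, one can compute in time $\poly(N)$ a multiset $\Sigma$ of $O(\log N)$ integers in $[0,L)$ such that for all $f,g:\Z_N\to\mathbb R$,
\[
\Big|\Ex_{t\in\Sigma}\sum_if(i)g(i-t)-\Ex_{0\le t<L}\sum_if(i)g(i-t)\Big|\le\lambda\|f\|_2\|g\|_2 .
\]
\end{lemma}

\begin{proof}
By Parseval's identity and the Cauchy--Schwarz inequality, it suffices that each character of $\Z_N$ have the same average on $\Sigma$ and on $[0,L)$, up to $\lambda$. Approximate the real and imaginary parts of the characters, within $\lambda/8$, by values in a fixed finite grid. By Hoeffding's inequality and the union bound, $O(\lambda^{-2}\log N)$ independent samples estimate the averages of all $2N$ resulting functions within $\lambda/4$, with positive probability. The method of conditional expectations finds such samples in polynomial time, since the conditional probability that a given estimate fails can be computed by dynamic programming.
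\end{proof}

\begin{lemma}\label{l:some}
For all constants $0<\eps<1/2$ and $M\ge1$ there is a power of two $K\ge M$ with the following property. For each $m$ one can construct, in time $\poly(m)$, a family of $(\log4m)^{O(1)}$ linear maps $A_i:\F_2^{Km}\to\F_2^m$ such that for every $S\subseteq\F_2^{Km}$ and $0\le h\le(1-\eps)m$,
\[
|A_i(S)|\le2^h\ \text{ for all } i\qquad\Longrightarrow\qquad|S|\le2^{Kh/M}.
\]
\end{lemma}

\begin{proof}
We first obtain the statement for some $M$ slightly larger than $1$. Let $B=\lceil4/\eps\rceil$, let $Q\ge6B/(\gamma\eps)$ be a power of two, and put $K_0=2Q$ and $N=(Q+B)m$. Write the input as $(a,b)$ with $a,b\in\F_2^{Qm}$, and extend $a$ and $b$ with zeros to length $N$. For $0\le t<Bm$, let $b^t$ be $b$ shifted by $t$ positions, so that $b^t(i)=b(i-t)$. Indices are taken modulo $N$, but only zeros wrap around. Take $\Sigma$ from Lemma~\ref{l:shifts} with $L=Bm$ and $\lambda=\eps/4$. Cut the vectors
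\[
a,\qquad b,\qquad a+b^t\quad(t\in\Sigma)
\]
into consecutive blocks of $m$ bits. These $O(\log 2m)$ blocks are our maps.

Suppose that each block takes at most $2^h$ values on $S\neq\emptyset$. Let $(a,b)$ be uniform on $S$. Then $H(a),H(b)\le Qh$, and $H(a+b^t)\le(Q+B)h$ for $t\in\Sigma$. Define $\kappa\ge0$ by $\log|S|=2Qh-\kappa$. Then $H(a\mid b)$ and $H(b\mid a)$ are both at least $Qh-\kappa$.

Draw $(a_1,b_1)$ uniformly from $S$. Given this pair, draw independently $a_2$ from the law of $a$ given $b=b_1$, and $b_2$ from the law of $b$ given $a=a_1$. Each of $(a_2,b_1)$, $(a_1,b_1)$, $(a_1,b_2)$ is uniform on $S$, and
\[
H(a_1,b_1,a_2,b_2)=H(a,b)+H(a\mid b)+H(b\mid a)\ge4Qh-3\kappa .
\]
We estimate the entropy of $W_t=a_2+b_2^t$, for $t\in\Sigma$, in two ways.

\smallskip
\emph{Upper bound.} Let $Z=(a_2+b_1^t,\ a_1+b_1^t,\ a_1+b_2^t)$. The vector $W_t$ is the sum of the three entries of $Z$, and it is also a function of $(a_2,b_2)$. Together, $Z$ and $(a_2,b_2)$ determine $b_1$ and $a_1$. By submodularity,
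\[
H(W_t)+H(a_1,b_1,a_2,b_2)\le H(a_2,b_2)+H(Z)\le2Qh+3(Q+B)h .
\]
Therefore
\begin{equation}\label{e:upper}
H(W_t)\le Qh+3Bh+3\kappa .
\end{equation}

\emph{Lower bound.} Fix a value of $(a_1,b_1)$, and compute entropies under this condition. Now $a_2$ and $b_2$ are independent. Let $f(i)$ be the entropy of bit $i$ of $a_2$ given the earlier bits of $a_2$. Define $g(i)$ in the same way for $b_2$, and put $\Phi=\sum_if(i)+\sum_ig(i)$. The bits of $W_t$ before position $i$ are determined by those of $a_2$ and $b_2^t$. So the chain rule and Lemma~\ref{l:bits} give
\[
H(W_t)\ge\tfrac12\Phi+\gamma\Big(\Phi-2\sum_if(i)g(i-t)\Big).
\]
Even under the condition, each block of $a_2$ takes at most $2^h$ values, so the sum of $f$ over a block is at most $h\le(1-\eps)m$. An interval of length $Bm$ in $\Z_N$ meets at most $B+1$ blocks. Hence the average of $f$ on such an interval is at most $(1+1/B)(1-\eps)\le1-3\eps/4$. The same holds for $g$. Consequently $\Ex_{0\le t<Bm}\sum_if(i)g(i-t)$ is at most $1-3\eps/4$ times each of $\sum_i f(i)$ and $\sum_i g(i)$. Since $0\le f,g\le1$, we also have $2\|f\|_2\|g\|_2\le\Phi$. By the choice of $\Sigma$,
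\[
\Ex_{t\in\Sigma}\ 2\sum_if(i)g(i-t)\le(1-3\eps/4)\Phi+(\eps/4)\Phi=(1-\eps/2)\Phi .
\]
Thus the average of $H(W_t)$ over $\Sigma$ is at least $(1+\gamma\eps)\Phi/2$. Now average over $(a_1,b_1)$. The mean of $\Phi$ is $H(a\mid b)+H(b\mid a)$, so
\begin{equation}\label{e:lower}
\Ex_{t\in\Sigma}H(W_t)\ge\Ex_{t\in\Sigma}H(W_t\mid a_1,b_1)\ge(1+\gamma\eps)(Qh-\kappa).
\end{equation}

Comparing \eqref{e:upper} and \eqref{e:lower} gives $5\kappa\ge\gamma\eps Qh-3Bh\ge\gamma\eps Qh/2$. Hence
\[
\log|S|\le(1-\eta)K_0h,\qquad\text{where }\eta=\gamma\eps/20 .
\]

For general $M$, choose $j$ with $(1-\eta)^j\le1/M$ and $K_0^j\ge M$, and put $K=K_0^j$. Take all compositions of the maps above along the lengths $K_0^jm,K_0^{j-1}m,\dots,m$. By induction on $i$, every intermediate image of $S$ of length $K_0^im$ has logarithmic size at most $(1-\eta)^iK_0^ih$. This is at most $(1-\eps)K_0^im$, so the induction continues. The case $i=j$ is the lemma.
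\end{proof}

\subsection{Merging the maps}

A \emph{curve} of degree at most $\Lambda$ is a map $\Gamma:\F_q\to\F_q^t$ whose coordinates are polynomials of degree at most $\Lambda$. It is important that the next bound does not depend on $t$.

\begin{lemma}\label{l:curves}
Let $0<\eps<1$ and $\Lambda\ge1$, and let $q$ be a power of two with $q^\eps\ge3\Lambda/p$. For $T\subseteq\F_q^t$, let $\widehat T$ be the union of the images of all curves $\Gamma$ of degree at most $\Lambda$ such that $\Gamma(y)\in T$ for at least $pq$ values of $y$. Then $|\widehat T|\le q|T|^{1/(1-\eps)}$.
\end{lemma}

\begin{proof}
We may assume $|\widehat T|\ge q$. Let $j=\lfloor\log_q|\widehat T|\rfloor$. Two independent uniform elements of $\widehat T$ collide under a random linear map $\phi:\F_q^t\to\F_q^j$ with probability at most $1/|\widehat T|+q^{-j}\le2q^{-j}$. So some $\phi$ satisfies $|\phi(\widehat T)|\ge q^j/2$. Every point of $\phi(\widehat T)$ lies on a curve of degree at most $\Lambda$ that takes values in $\phi(T)$ for at least $pq$ arguments.

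For a positive integer $\ell$, put $D=\ell q/2-1$ and $\mu=\ell+\lceil\ell\Lambda/(2p)\rceil$. Suppose that $|T|\binom{\mu+j-1}{j}<\binom{D+j}{j}$. Then some nonzero polynomial $P$ of degree at most $D$ vanishes with multiplicity at least $\mu$ on $\phi(T)$. Restrict a Hasse derivative of $P$ of order less than $\ell$ to one of the curves above. The restriction has degree at most $\Lambda D$, and it has at least $(\mu-\ell+1)pq>\Lambda D$ zeros, counted with multiplicity. So it is zero. Hence $P$ has multiplicity at least $\ell$ at every point of $\phi(\widehat T)$. This is impossible, because $\ell q^j/2>Dq^{j-1}$.

Therefore $|T|\ge\binom{D+j}{j}/\binom{\mu+j-1}{j}$ for every $\ell$. Letting $\ell\to\infty$ gives
\[
|T|\ge\Big(\frac{q}{2+\Lambda/p}\Big)^j\ge q^{(1-\eps)j},
\]
and the lemma follows from $|\widehat T|<q^{j+1}$.
\end{proof}

\begin{proposition}\label{p:cond}
For all constants $0<\eps<1/2$ and $M\ge1$ there is a power of two $K\ge M$ with the following property. For each $m\le n^2$ there are linear maps $E_y:\F_2^{Km}\to\F_2^m$, whose matrices are computable in time $\poly(n)$, such that for all $w$ and $z$, with probability at least $1-p$ over $y$,
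\[
C(E_yw\mid y,z)\gtrsim\min\Big\{(1-\eps)m,\ \frac MK\,C(w\mid z)\Big\}.
\]
The length of $y$ is $O(s)$ and does not depend on $m$.
\end{proposition}

\begin{proof}
Take $K$ and the maps $A_i$ from Lemma~\ref{l:some} with constants $\eps/2$ and $2M$. Let $\Lambda=(\log n)^{O(1)}$ bound their number for all $m\le n^2$. Put $h_0=\max_iC(A_iw\mid z)$. If $h_0+1\le(1-\eps/2)m$, apply that lemma to the set of all $w'$ with $\max_iC(A_iw'\mid z)\le h_0$. This set is enumerable, so (F1) gives $C(w\mid z)\lesssim Kh_0/(2M)$. In either case,
\begin{equation}\label{e:somewhere}
h_0\gtrsim\min\Big\{(1-\eps/2)m,\ \frac{2M}K\,C(w\mid z)\Big\}.
\end{equation}

Let $q$ be the least power of two with $q^{\eps/2}\ge3\Lambda/p$. Then $\log q=O(s)$. After padding with fewer than $\log q$ zeros, view each $A_iw$ as a vector over $\F_q$. Let $\Gamma_w$ be the Lagrange interpolation curve through these vectors, at fixed distinct arguments. For $y\in\F_q$, let $E_yw$ consist of the first $m$ bits of $\Gamma_w(y)$. This is $\F_2$-linear in $w$.

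Let $h$ be the least integer such that $C(\Gamma_w(y)\mid z)\le h$ for at least $pq$ values of $y$. Then $C(\Gamma_w(y)\mid z)\ge h$ with probability at least $1-p$. Let $T$ be the set of vectors of complexity at most $h$ given $z$. The set $\widehat T$ is enumerable from $z$ and parameters, and it contains every $A_iw$. Lemma~\ref{l:curves} and (F1) give $h\gtrsim(1-\eps/2)h_0$. Combine this with \eqref{e:somewhere}. Truncating $\Gamma_w(y)$ and adding $y$ to the condition cost only $O(\log q+\log n)=O(\log n)$ bits.
\end{proof}

\subsection{The two operations}

\begin{lemma}\label{l:front}
For each sufficiently large power of two $L\le n^2/4$ there are invertible linear maps $P_y$ of $\F_2^{3L}$, computable in time $\poly(n)$, with the following property. If $C(w\mid z)\le L/8$, then with probability $1-O(p)$ over $y$, the string $w'$ formed by the first $L$ bits of $P_yw$ satisfies
\[
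C(w\mid w',y,z)\lesssim\tfrac1{16}\,C(w\mid z).
\]
The length of $y$ is $O(s)$ and does not depend on $L$.
\end{lemma}

\begin{proof}
Pad $w$ to length $4L$, and use Proposition~\ref{p:cond} with $\eps=1/4$, $M=16$ and $m=4L/K$. Apply the map $K/4$ times to $w$, with independent seeds, which together form $y$.

Before an application, let $z'$ consist of $z$ and the earlier seeds and outputs. Then $(16/K)C(w\mid z')\lesssim m/2$. So, with probability at least $1-p$, the new output has complexity $\gtrsim(16/K)C(w\mid z')$ given $z'$ and its seed. By (F2), adding the seed and the output to the condition leaves $w$ with complexity $\lesssim(1-16/K)C(w\mid z')$. After all the applications the factor is $(1-16/K)^{K/4}\le e^{-4}<1/16$.

The outputs together are the values of $L$ linear forms on $\F_2^{3L}$. Choose a basis of their span and extend it to a basis of all linear forms. Let $P_y$ have this basis as its rows, in that order. Then $w'$ and $y$ determine all the outputs.
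\end{proof}

\begin{lemma}\label{l:walk}
Let $m\le n^2$ be even, $u\in\F_2^k$, $w\in\F_2^m$ and $u'=u+G_m(w)$. If $C(w\mid u,z)\gtrsim m-e$, then
\[
C(u'\mid z)\gtrsim\min\{k-e,\ C(u\mid z)+m-2e\}.
\]
\end{lemma}

\begin{proof}
Put $\alpha=C(u\mid z)$ and $\beta=C(u'\mid z)$. Let $A$ and $B$ be the sets of $k$-bit strings whose complexity given $z$ is at most $\alpha$ and at most $\beta$, respectively. The pairs counted in \eqref{e:mix} can be enumerated, and $(u,w)$ is one of them. By (F2) and (F1),
\[
\alpha+m-e\ \lesssim\ C(u,w\mid z)\ \lesssim\ m+\max\Big\{\alpha+\beta-k,\ \frac{\alpha+\beta-m}2\Big\}.
\]
The first term in the maximum gives $\beta\gtrsim k-e$, and the second gives $\beta\gtrsim\alpha+m-2e$.
\end{proof}

\subsection{The algorithm}

\begin{proof}[Proof of Theorem~\ref{t:key}]
Put $r_i=2^{i-5}$. Let $J$, $i_0$, $i_1$ be the least integers with
\[
r_J\ge3n,\qquad r_{i_0}\ge\log^3n,\qquad r_{i_1}\ge c_2\log n,
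\]
where $c_2$ is a large integer constant. We count these indices among the parameters, so the constants hidden in $\lesssim$ do not depend on $c_2$.

The algorithm maintains a fingerprint $u\in\F_2^k$, initially zero, and a buffer $v\in\F_2^{2^J}$, initially $x$ padded with zeros. Write $v_j$ for the prefix of $v$ of length $2^j$. There are rounds $i=J,J-1,\dots,i_1+1$, in which two kinds of operation are performed.

\begin{itemize}
\item A \emph{move} draws a fresh seed $y$, computes a string $w\in\F_2^m$, and replaces $u$ by $u+G_m(w)$.

If $i>i_0$, then $m=2^i/K$ and $w=E_yv_i$, where $K$ and $E_y$ come from Proposition~\ref{p:cond} with $\eps=1/10$ and $M=1024$.

If $i\le i_0$, then $m=r_i/32$ and $w=\Ext(x,y)$, where $\Ext$ is the $(2m,p/2)$ extractor of Theorem~\ref{t:guv}(a), truncated to $m$ bits.

In both cases $m\le r_i/32$ and $r_i/m=O(1)$.

\item A \emph{sweep} is even or odd, and draws one fresh seed $y$. It \emph{treats} every $j$ of its parity with $i-1\le j\le J-1$. To treat $j$ is to apply the map $P_y$ of Lemma~\ref{l:front}, with $L=2^{j-1}$, to the segment of $v$ in positions $2^{j-1}+1,\dots,2^{j+1}$. The segments in one sweep are disjoint.
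\end{itemize}
Round $i$ consists of $2r_i/m$ moves. If $i>i_0$, these are followed by six sweeps, alternately even and odd. The final value of $u$ is $F(x,\sigma)$, where $\sigma$ is the concatenation of all seeds.

The running time is polynomial. Each of the $O(\log n)$ rounds with $i>i_0$ uses $O(s)$ random bits. Each of the $O(\log\log n)$ other rounds uses $O(\log n)$. The total is $O(s\log n)=O(\Delta)$, and it does not depend on $x$ or $k$.

\medskip
Fix $x$ and $z$ with $C(x\mid z)\le k$. At any moment, let $\sigma$ denote the seeds drawn so far, and put
\[
R=C(x\mid u,\sigma,z),\qquad R_j=C(x\mid u,v_j,\sigma,z).
\]
Both $u$ and $v$ are computable from $x$, $\sigma$ and parameters. We always have $R_j\lesssim R$. We also have $R_J\lesssim0$, because the transformations of $v$ are invertible and are determined by $\sigma$ and parameters.

Call a move in round $i$ \emph{successful} if, just before it, either $R<0.4r_i$ or $C(w\mid u,\sigma,y,z)\gtrsim0.9m$.

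\begin{claim}\label{c:move}
If $R\le r_i$ at the start of round $i$ and all its moves are successful, then $R\le0.45r_i$ after these moves.
\end{claim}

Indeed, consider one move, and let $u'$ and $R'$ be the new values. The pair $(u',w)$ determines $u$, so $R'\lesssim R+m$. If $R<0.4r_i$, this gives $R'\lesssim(0.4+1/32)r_i$. Otherwise put $z'=(\sigma,y,z)$, and note that $C(x\mid z')\lesssim k$. By (F2) and Lemma~\ref{l:walk} with $e=0.1m$,
\[
R'\lesssim C(x\mid z')-C(u'\mid z')\lesssim\max\{0.1m,\ R-0.8m\}.
\]
For large $c_2$, the $O(\log n)$ terms are a small fraction of $m$. So in both cases $R'\le\max\{0.45r_i,\ R-m/2\}$. There are $2r_i/m$ moves, and the claim follows.

\medskip
\emph{The rounds with $i>i_0$.} Let $\tau=c_3\log n$, where the constant $c_3$ is used only in the analysis. We show that, outside the failure events indicated below, round $i$ starts with
\begin{equation}\label{e:inv}
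R\le r_i\qquad\text{and}\qquad R_j\le4^{i-j-1}r_i+(J+1-j)\tau\quad\text{for } i\le j\le J .
\end{equation}
For $i=J$ this holds when $c_3$ is large, since $R\lesssim k\le2n$ and $R_J\lesssim0$. Assume that it holds for some $i>i_0$. A round has a bounded number of operations, so all additive errors incurred within it sum to $O(\log n)$. The constant in this bound does not depend on $c_3$.

Consider the moves first. They do not change $v$, and $w$ is determined by $v_i$ and $y$. So for $j\ge i$ the old $u$ can be recovered from the new one, $v_j$ and $y$. Hence each $R_j$ with $j\ge i$ grows by at most $O(\log n)$. In particular, $R_i\le r_i/4+O(\log^2n)$ during the moves. If $R\ge0.4r_i$, then by (F2) and $r_i\ge\log^3n$,
\[
C(v_i\mid u,\sigma,z)\gtrsim R-R_i\ge r_i/10 .
\]
Since $(1024/K)(r_i/10)\ge m$, Proposition~\ref{p:cond} shows that the move is successful with probability at least $1-p$. By Claim~\ref{c:move}, we reach $R\le0.45r_i$.

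Now consider a sweep. It does not change $u$, so $R$ grows by at most $O(\log n)$. If $j$ is not treated, then each segment lies entirely inside or entirely outside $v_j$. Given $y$, the new $v_j$ therefore determines the old one, and $R_j$ grows by at most $O(\log n)$.

Suppose that $j$ is treated. Let $w$ be its segment and let $z'=(u,v_{j-1},\sigma,z)$, both taken before the sweep. Neither depends on $y$. By (F2),
\[
C(w\mid z')\lesssim R_{j-1}-R_{j+1}\lesssim0.45r_i ,
\]
so $C(w\mid z')\le r_i\le2^{j-1}/8$, and Lemma~\ref{l:front} applies. Given $y$, the new $v_j$ determines the old $v_{j-1}$ and the string $w'$ of that lemma. To describe $x$, we first describe $w$ and then describe $x$ given $w$ and $z'$. So with probability $1-O(p)$ the new value of $R_j$ satisfies
\begin{equation}\label{e:sweep}
R_j'\lesssim\tfrac1{16}(R_{j-1}-R_{j+1})+R_{j+1}=\tfrac1{16}R_{j-1}+\tfrac{15}{16}R_{j+1}.
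\end{equation}
We take a union bound over the treated $j$, so it does no harm that they share the seed.

To iterate \eqref{e:sweep}, define for $i-2\le j\le J$ and $\mu\ge1$
\[
\beta_\mu(j)=\mu\,4^{i-2-j}r_{i-1}+(J+1-j)\tau .
\]
Before the first sweep, $R_j\lesssim\beta_8(j)$ for all these $j$. For $j\ge i$ this comes from \eqref{e:inv}, and for the two smaller values it comes from $R_j\lesssim R\le0.45r_i$. At the endpoints $j=i-2$ and $j=J$, the bound $R_j\lesssim\beta_1(j)$ holds throughout the sweeps. For interior $j$ and $\mu\ge2$, since $\frac4{16}+\frac{15}{64}<\frac12$,
\[
\tfrac1{16}\beta_\mu(j-1)+\tfrac{15}{16}\beta_\mu(j+1)\le\beta_{\mu/2}(j)-\tfrac78\tau .
\]
A pair of sweeps treats every interior $j$ once. It thus turns the bounds $R_j\lesssim\beta_\mu(j)$ into $R_j\lesssim\beta_{\mu/2}(j)-\frac78\tau$ for all interior $j$. After three pairs,
\[
R_j\lesssim\beta_1(j)-\tfrac78\tau\qquad\text{for } i-1\le j\le J-1 .
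\]
For large $c_3$ the term $\frac78\tau$ absorbs the errors of the round, and $R_j\le\beta_1(j)$. Moreover $R_J\le\tau$, and $R\le0.45r_i+O(\log n)\le r_{i-1}$. This is \eqref{e:inv} for $i-1$. No hidden error term is carried to the next round.

\medskip
\emph{The rounds with $i\le i_0$.} We now need only the bound $R\le r_i$ at the start of round $i$. For $i=i_0$ it is part of \eqref{e:inv}. By Claim~\ref{c:move}, it is preserved if the moves are successful.

Before a move, put $z'=(u,\sigma,z)$ and let $T$ be the set of $m$-bit strings of complexity less than $m-s-1$ given $z'$. Its density is less than $p/2$. By the extractor property, fewer than $2^{2m}$ strings $x'$ satisfy $\Pr_y[\Ext(x',y)\in T]\ge p$. These strings can be enumerated, so each has $C(x'\mid z')\lesssim2m=r_i/16$. If $R\ge0.4r_i$ and $c_2$ is large, then $x$ is not among them. In that case $C(w\mid z')\ge m-s-1$ with probability at least $1-p$. As $s$ and $|y|$ are $O(\log n)$, the move is then successful.

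\medskip
We have excluded $O(\log^2n)$ failure events. Each has probability $O(p)$, conditioned on any earlier seeds for which no failure has occurred. Their total probability is $O(p\log^2n)\le\delta$. If none occurs, the algorithm ends with $R\le r_{i_1}\le2c_2\log n$. So the theorem holds with $c_1=2c_2$.
\end{proof}

\section{Comparison with the lower bounds}\label{s:lb}

Consider an algorithm that always halts, uses $r$ random bits, and outputs a list of size $T$ that contains a $c$-short program for $x$ with probability at least $1/2$. Bauwens and Zimand~\cite[Section~5]{bz14} proved that
\[
T=\Omega\Big(\frac n{c+1}\Big),\qquad 2^c(c+1)^2\,T=\Omega(n^2),\qquad 2^r(c+1)^2\,T=\Omega(n^2).
\]
By the first bound, the list size in Theorem~\ref{t:main} is optimal for its overhead, up to a constant factor. By the other two, lists of size at most $n$ with polylogarithmic overhead require $c,r\ge\log n-O(\log\log n)$. So for constant $\delta$, both our overhead and our number of random bits are within a factor $O(\log\log n)$ of optimal.

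They also considered the task of producing a short program from the pair $(x,C(x))$. They showed that, for some constant $\alpha>0$, no deterministic algorithm achieves overhead $\alpha n$ in computably bounded time, whereas probabilistic polynomial time achieves $O(\log^2n)$. Theorem~\ref{t:target} lowers the latter to $O(\log n\log\log n)$.

Whether overhead $O(\log n)$ is possible in polynomial time with linear lists remains open. The factor $\log\log n$ enters our construction through the number of shifts, through the number of final rounds, and through the union bound. The last seems the hardest to avoid: there are $\log n$ rounds, a failed round is never repaired, and so each must fail with probability $O(1/\log n)$.

\begin{thebibliography}{99}\small

\bibitem{aks} M.~Ajtai, J.~Koml\'os, E.~Szemer\'edi. Sorting in $c\log n$ parallel steps. \emph{Combinatorica} 3, 1983.

\bibitem{aghp} N.~Alon, O.~Goldreich, J.~H{\aa}stad, R.~Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Structures Algorithms} 3, 1992.

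\bibitem{arikan} E.~Ar{\i}kan. Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels. \emph{IEEE Trans. Inform. Theory} 55, 2009.

\bibitem{bmvz} B.~Bauwens, A.~Makhlin, N.~Vereshchagin, M.~Zimand. Short lists with short programs in short time. CCC 2013. arXiv:1301.1547.

\bibitem{bz14} B.~Bauwens, M.~Zimand. Linear list-approximation for short programs (or the power of a few random bits). CCC 2014. arXiv:1311.7278.

\bibitem{bz23} B.~Bauwens, M.~Zimand. Universal almost optimal compression and Slepian-Wolf coding in probabilistic polynomial time. \emph{J. ACM} 70, 2023. arXiv:1911.04268.

\bibitem{bfl} H.~Buhrman, L.~Fortnow, S.~Laplante. Resource-bounded Kolmogorov complexity revisited. \emph{SIAM J. Comput.} 31, 2001.

\bibitem{crvw} M.~Capalbo, O.~Reingold, S.~Vadhan, A.~Wigderson. Randomness conductors and constant-degree lossless expanders. STOC 2002.

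\bibitem{cw} K.~Cheng, R.~Wu. Matrix samplers and quantum-proof extractors: their correspondence and almost-optimal constructions. arXiv:2610.37122, 2026.

\bibitem{dmoz} D.~Doron, D.~Moshkovitz, J.~Oh, D.~Zuckerman. Almost Chor-Goldreich sources and adversarial random walks. STOC 2023.

\bibitem{dkss} Z.~Dvir, S.~Kopparty, S.~Saraf, M.~Sudan. Extensions to the method of multiplicities, with applications to Kakeya sets and mergers. \emph{SIAM J. Comput.} 42, 2013. arXiv:0901.2529.

\bibitem{ds} Z.~Dvir, A.~Shpilka. Towards dimension expanders over finite fields. \emph{Combinatorica} 31, 2011.

\bibitem{dw} Z.~Dvir, A.~Wigderson. Kakeya sets, new mergers, and old extractors. \emph{SIAM J. Comput.} 40, 2011.

\bibitem{gw} O.~Goldreich, A.~Wigderson. Tiny families of functions with random properties: a quality-size trade-off for hashing. \emph{Random Structures Algorithms} 11, 1997.

\bibitem{gr} B.~Green, I.~Ruzsa. On the arithmetic Kakeya conjecture of Katz and Tao. \emph{Period. Math. Hungar.} 78, 2019.

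\bibitem{guv} V.~Guruswami, C.~Umans, S.~Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J. ACM} 56, 2009.

\bibitem{lv} M.~Li, P.~Vit\'anyi. \emph{An Introduction to Kolmogorov Complexity and Its Applications}. Springer, 4th edition, 2019.

\bibitem{lz} X.~Li, Y.~Zhong. Explicit directional affine extractors and improved hardness for linear branching programs. CCC 2024. arXiv:2304.11495.

\bibitem{raz} R.~Raz. Extractors with weak random seeds. STOC 2005.

\bibitem{rrv} R.~Raz, O.~Reingold, S.~Vadhan. Extracting all the randomness and reducing the error in Trevisan's extractors. \emph{J. Comput. System Sci.} 65, 2002.

\bibitem{shoup} V.~Shoup. New algorithms for finding irreducible polynomials over finite fields. \emph{Math. Comp.} 54, 1990.

\bibitem{tao} T.~Tao. Sumset and inverse sumset theory for Shannon entropy. \emph{Combin. Probab. Comput.} 19, 2010.

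\bibitem{tu} A.~Ta-Shma, C.~Umans. Better condensers and new extractors from Parvaresh-Vardy codes. CCC 2012.

\bibitem{teutsch} J.~Teutsch. Short lists for shortest descriptions in short time. \emph{Comput. Complexity} 23, 2014.

\bibitem{wz} A.~Wigderson, D.~Zuckerman. Expanders that beat the eigenvalue bound: explicit construction and applications. \emph{Combinatorica} 19, 1999.

\end{thebibliography}

\end{document}
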